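\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NA}{\mathbb{N}\langle A\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\go}[1]{\xrightarrow{\,#1\,}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\title{The inclusion problem for finite codes is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
No algorithm decides whether a finite code is contained in a finite maximal code, even over two letters. This disproves the inclusion conjecture. The main tool is a construction of factorizing codes from unambiguous automata.
\end{abstract}
\maketitle

\section{Introduction}

A \textit{finite completion} of a code $X\subseteq A^*$ is a finite maximal code over $A$ which contains $X$. The \textit{inclusion problem} asks whether a given finite code has a finite completion. The \textit{inclusion conjecture} states that this problem is decidable; see the research problems of \cite{BPR} and the introduction of \cite{DF}.

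\medskip

If infinite completions are allowed, there is no obstruction: by a theorem of Ehrenfeucht and Rozenberg \cite{ER}, each rational code lies in a rational maximal code. But Markov \cite{Mar} and Restivo \cite{Res} found finite codes with no finite completion, such as $\{a^5,ba^2,ab,b\}$. Later work relates the problem to factorizations of cyclic groups \cite{RSS,Lam,Cor}. In particular, De Felice \cite{DF} decides it for codes made of words of $a^*(A\setminus\{a\})a^*$ and of a word $a^n$, where $n$ is a product of at most two primes. The analogous problem within the class of bifix codes is decidable too \cite{BPR}.

\medskip

We show that the conjecture is false. The inclusion problem is undecidable over each alphabet with at least two letters, even for codes which contain a power of every letter. More precisely, the finite codes which lie in a factorizing code cannot be separated recursively from those which have no finite completion at all. See Theorem \ref{main}, and Example 1 for the basic mechanism.

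\medskip

Our starting point is the identity $A^*=SY^*P+F$ for a maximal code $Y$, from which Lavall\'ee, Reutenauer, Retakh and Perrin \cite{LRRP} derive identities in the probabilistic free field. If $Y$ is finite, this identity cuts each word at bounded intervals. By prescribing finitely many words of $Y$, we control where the cuts fall, so that the other words of $Y$ have to describe a tiling of the quarter plane. Our rows and columns imitate those of monoids of unambiguous relations (\cite{BPR}, \cite[Section 4.1]{LRRP}).

\medskip

Conversely, from a suitable periodic tiling we must build a finite maximal code. This is done by Theorem \ref{completion}, a general completion theorem, which is proved by a computation with noncommutative series in Section 3. Section 4 applies it to tilings, and Section 5 reduces the alphabet. The Appendix proves the variant of the domino problem that we need.

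\section{Basics}

\subsection{Series and codes}

We compute in the ring $\Z\langle\langle A\rangle\rangle$ of noncommutative series over a finite alphabet $A$, and write a language as the sum of its words. We denote by $\NA$ the set of polynomials with nonnegative coefficients. A set $Y$ of nonempty words is a \textit{code} if the series $Y^*=(1-Y)^{-1}$ has coefficients $0$ and $1$. A finite code $Y$ is \textit{factorizing} if $A^*=SY^*P$ for some finite languages $S,P$; equivalently, $Y-1=P(A-1)S$. A factorizing code is maximal \cite{Reu,BPR}.

The following lemma is classical; see \cite{BPR} and \cite[Section 4.2]{LRRP}.

\begin{lem}\label{SPF}
For each finite maximal code $Y$ over $A$, there are finite languages $S,P,F$, with $1\in S$ and $1\in P$, such that $A^*=SY^*P+F$.
\end{lem}

In particular, the products $SY^*$ and $Y^*P$ are unambiguous.

\begin{lem}\label{criterion}
Let $S,P,Y\in\NA$, where $Y$ has no constant term. If some series $R$ satisfies $A^*=SR$ and $R=YR+P$, then $Y$ is a factorizing code.
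\end{lem}

\begin{proof}
We have $R=Y^*P$, hence $A^*=SY^*P$. Thus $S$ and $P$ have constant term $1$, and the coefficients of $S$, $Y^*$ and $P$ are at most $1$.
\end{proof}

\subsection{Automata}

An \textit{automaton} is here a finite set $Q$ of states with transitions labelled $a$ or $b$. If $\rho$ is a state or a set of states, and $u\in\{a,b\}^*$, then $\rho u$ is the set of states reached from $\rho$ by paths labelled $u$.

A \textit{system} is a pair $(Q,\cD)$, where $\cD$ is a family of subsets of $Q$, called \textit{configurations}, with the following property: for $\rho\in\cD$ and $\beta\in\{a,b\}$, the sets $q\beta$, $q\in\rho$, are pairwise disjoint, and their union $\rho\beta$ is in $\cD$. Thus $\cD$ is a deterministic automaton.

\subsection{Tilings}

A \textit{tile set} consists of a finite set $T$, two relations $H,V\subseteq T\times T$ and a tile $\tau_0\in T$. A \textit{tiling} is a map $g:\N^2\to T$ with $g(0,0)=\tau_0$ and
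\[
(g(i,j),g(i+1,j))\in H,\qquad (g(i,j),g(i,j+1))\in V\qquad(i,j\in\N).
\]
A \textit{cyclic solution} consists of an integer $N\geq1$, residues $t_1,t_2\in\Z/N\Z$ and a map $f:\Z/N\Z\to T$ with $f(0)=\tau_0$ and
\[
(f(\varphi),f(\varphi+t_1))\in H,\qquad (f(\varphi),f(\varphi+t_2))\in V\qquad(\varphi\in\Z/N\Z).
\]

\begin{lem}\label{domino}
No recursive set of tile sets contains all those which have a cyclic solution and none of those which have no tiling.
\end{lem}

This is a variant of results of Wang \cite{Wang} and of Gurevich and Koryakov \cite{GK}; see the Appendix.

\section{Completion of schemes}

\subsection{Schemes}

A \textit{scheme} consists of a set $\{1,\ldots,M\}$ of \textit{places}, a set $\Delta$ of transitions $(x,\beta,y)$ between places, with $\beta\in\{a,b\}$, and two finite families of sets of places, called \textit{rows} and \textit{columns}. Its alphabet $A$ consists of $a$, $b$, letters $e_1,\ldots,e_{M-1}$, a letter $\ell_I$ for each row $I$, and a letter $r_J$ for each column $J$. Put
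\[
p_x=e_1\cdots e_{x-1},\qquad s_x=e_x\cdots e_{M-1},\qquad \pi=e_1\cdots e_{M-1}=p_xs_x.
\]
The \textit{language of the scheme} is the finite set
\[
X=\{s_x\beta p_y\mid (x,\beta,y)\in\Delta\}\cup\{\ell_Ip_x\mid x\in I\}\cup\{s_xr_J\mid x\in J\},
\]
where $I$ ranges over the rows and $J$ over the columns.

\subsection{Cuts}\label{cuts}

Suppose that $X$ lies in a finite maximal code $Y$. Take $S,P,F$ as in Lemma \ref{SPF}, and let $\nu$ exceed the length of each word of $Y\cup S\cup P\cup F$. For a nonempty word $u=\beta_1\cdots\beta_n$ over $\{a,b\}$, write
\[
x\go{u}y\quad\text{if}\quad s_x\beta_1\pi\beta_2\cdots\pi\beta_np_y\in Y^*.
\]
These relations compose as paths do, and they include the transitions in $\Delta$.

For a row $I$ and a column $J$, consider the word
\[
W(I,u,J)=\ell_I\,\pi\beta_1\pi\cdots\beta_n\pi\, r_J.
\]
In each copy of $\pi$, the place $x$ marks the position between $p_x$ and $s_x$. We call $x$ \textit{accessible} in this copy if the prefix ending there is in $SY^*$, and \textit{coaccessible} if the suffix starting there is in $Y^*P$. The places of $I$ are accessible in the first copy, and accessibility propagates forward along the arrows just defined. Dually, coaccessibility propagates backward from $J$.

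\begin{lem}\label{conflict}
In a given copy of $\pi$, two distinct accessible places do not lie in a common column, and two distinct coaccessible places do not lie in a common row.
\end{lem}

\begin{proof}
Let $wp_x,wp_y\in SY^*$, with $x\neq y$ in a column $J'$. Then $w\pi r_{J'}$ has two factorizations in $SY^*$, ending with $s_xr_{J'}$ and $s_yr_{J'}$ respectively. This is impossible. The other assertion is symmetric.
\end{proof}

If $n\geq\nu$, then $W(I,u,J)$ has a factorization in $SY^*P$. We call \textit{cuts} the boundaries of its factors. Any $\nu$ consecutive copies of $\pi$ contain a cut, and its place is both accessible and coaccessible.

\medskip

\noindent\textbf{Example 1.} Let $\Delta$ consist of the loops $(x,a,x)$, $1\leq x\leq4$. Take the rows $I=\{1,2\}$, $\{1,4\}$, $\{2,3\}$ and the columns $J=\{3,4\}$, $\{1,3\}$, $\{2,4\}$. Throughout $W(I,a^n,J)$, the places $1,2$ are accessible and $3,4$ are coaccessible. By Lemma \ref{conflict}, no cut has one of these four places. If $M=4$, then $X$ has no finite completion. If $M=5$, a finite completion must cut these words at the place $5$, although $X$ prescribes nothing there.

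\subsection{Models}

Given a system $(Q,\cD)$, let $\widehat Q$ be the disjoint union of two copies of the automaton $Q$ and two copies of the automaton $\cD$. We write its states $[q,1]$, $[q,2]$, $[\rho,3]$, $[\rho,4]$, and call the second component the \textit{type}. Each $\rho\in\cD$ defines two \textit{full rows}:
\[
\{[q,1]\mid q\in\rho\}\cup\{[\rho,4]\}\qquad\text{and}\qquad \{[q,2]\mid q\in\rho\}\cup\{[\rho,3],[\rho,4]\}.
\]
A pair $(E,E')$ of subsets of $Q$ is \textit{admissible} if
\[
|\rho\cap E'|\leq|\rho\cap E|\leq1\qquad\text{for all }\rho\in\cD.
\]
It defines a \textit{full column}, made of the $[q,1]$ with $q\in E$, the $[q,2]$ with $q\in E'$, the $[\rho,3]$ such that $\rho$ meets $E$ but not $E'$, and the $[\rho,4]$ such that $\rho$ does not meet $E$. A full row and a full column have exactly one common element.

Consider a scheme where $M$ is a multiple of $4$. We divide its places into \textit{cells} of four consecutive places, which have \textit{types} $1,2,3,4$ in this order. A \textit{model} of the scheme is a system $(Q,\cD)$ together with, for each cell, a pair $(q,\rho)$ such that $q\in\rho\in\cD$, subject to the conditions below. We denote by $(q_x,\rho_x)$ the pair of the cell containing $x$. If $x$ has type $i$, we put $\lambda(x)=[q_x,i]$ for $i=1,2$, and $\lambda(x)=[\rho_x,i]$ for $i=3,4$.
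\begin{itemize}
\item[(M1)] Each cycle of $Q$ contains some $q_x$, and each cycle of $\cD$ some $\rho_x$.
\item[(M2)] For all $x$ and $\beta$, $\lambda$ maps $\{y\mid(x,\beta,y)\in\Delta\}$ injectively into $\lambda(x)\beta$.
\item[(M3)] $\lambda$ maps each row injectively into a full row, and maps each column into a full column.
\end{itemize}
No bound is imposed on the size of $Q$.

\subsection{Results}

\begin{thm}\label{completion}
The language $X$ of a scheme which has a model is contained in a factorizing code. More precisely, there are a series $R$ and polynomials $S,U,P\in\NA$, where $U$ has no constant term, such that
\[
A^*=SR,\qquad R=(X+U)R+P,
\]
and each word beginning with a letter $\ell_I$ has coefficient $1$ in $R$.
\end{thm}

\subsection{Proof of the theorem}

We say that the letter $e_x$ \textit{leaves} the place $x$, and that $a$, $b$ and the $r_J$ leave $M$. For a series $Z$, let $Z|_x$ be its restriction to the words whose first letter leaves $x$, and put $Z|_{\neq x}=Z-Z|_x$. Let $Z|_0$ be its restriction to the empty word and the words beginning with some $\ell_I$. Thus $Z=\sum_{x=0}^MZ|_x$. We put $\overline Z=A^*-Z$.

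We define simultaneously three series $R_0,R_1,R_2$ and, for each $\omega\in\widehat Q$ and each place $x$, series $K(\omega,x)$ and $K^+(\omega,x)$. The series $R$ will be $R_0$. One may think of $K(\omega,x)$ as the set of words accepted from $\omega$ at $x$: the automaton follows the word as long as its letters come in the expected order, and the rest is tested against a series $L$. The equations are
\begin{equation}\label{K}
\begin{aligned}
K(\omega,x)&=K^+(\omega,x)+L(\omega,x)|_{\neq x},\\
K^+(\omega,x)&=e_xK(\omega,x+1)\qquad(x<M),\\
K^+(\omega,M)&=\sum_{\beta\in\{a,b\}}\ \sum_{\omega'\in\omega\beta}\beta K(\omega',1)+\sum_Jr_JK_J(\omega).
\end{aligned}
\end{equation}
To define $K_J$, choose a full column containing $\lambda(J)$. If $\omega$ has type $1$, $2$ or $3$, then $K_J(\omega)$ is $R_0$ when $\omega$ is in this full column, and $0$ otherwise. If $\omega$ has type $4$, the respective values are $A^*$ and $\overline R_0$.

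To define $L$, call $\omega$ \textit{active at $x$} if its first component is $q_x$ or a configuration containing $q_x$. If $\omega$ is not active at $x$, then $L(\omega,x)$ is $A^*$ when $\omega$ has type $4$, and $0$ otherwise. If it is active, $L(\omega,x)$ is given by the following table, where the line is the type of $\omega$ and the column is the type of $x$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
 &1&2&3&4\\ \hline
1&R_1&A^*&A^*&\overline R_2\\
2&0&R_0&\overline R_2&0\\
3&R_1&\overline R_0&R_2&\overline R_2\\
4&\overline R_1&0&0&R_2
\end{array}
\]
Finally, put $\Sigma_j(x)=\sum_{q\in\rho_x}K^+([q,j],x)$ for $j=1,2$. We let $R_i|_0=A^*|_0$ for $i=0,1,2$, and for each place $x$,
\begin{align*}
R_0|_x&=K^+(\lambda(x),x),\\
R_2|_x&=\Sigma_1(x),\ \Sigma_2(x),\ \Sigma_1(x),\ A^*|_x\quad\text{for $x$ of type $1,2,3,4$ respectively},\\
R_1|_x&=R_2|_x\ \text{ if $x$ has type $3$},\qquad R_1|_x=R_0|_x\ \text{ otherwise}.
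\end{align*}
These equations determine all coefficients by induction on the length of words: for a given length, one computes first the $K^+$, then the $R_i$, then the $K$.

The same induction shows that, for each full row $\Omega$ and each place $x$,
\begin{equation}\label{rowsum}
\sum_{\omega\in\Omega}K(\omega,x)=A^*,\qquad\sum_{\omega\in\Omega}K^+(\omega,x)=A^*|_x.
\end{equation}
Indeed, the sets $\omega\beta$, $\omega\in\Omega$, partition a full row. The $K_J(\omega)$ add up to $A^*$, because $\Omega$ meets each full column once. So do the $L(\omega,x)$, because lines $1,4$ of the table add up to $A^*$, and so do lines $2,3,4$.

Since $\lambda(x)$ is active at $x$, the diagonal of the table gives
\begin{equation}\label{diag}
K(\lambda(x),x)=R_0+(R_i-R_0)|_{\neq x},
\end{equation}
with $i=1,0,2,2$ for $x$ of type $1,2,3,4$. This series is $R_1$ for type $1$ and $R_0$ for type $2$.

To \textit{unfold} $K(\omega,x)$ is to apply (\ref{K}) repeatedly, stopping at each term of the form $K(\lambda(y),y)$. By (M1), this process terminates. It writes $K(\omega,x)$ as a finite sum of series $K(\lambda(y),y)$, $K_J(\omega')$ and $L(\omega',y)|_{\neq y}$ with $\omega'\neq\lambda(y)$, each multiplied on the left by a word. All states which occur have the type of $\omega$.

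\medskip

\noindent\textit{First step: the polynomial $S$.} Let $\cN$ be the set of series $UR_0$ with $U\in\NA$, and $\cN^+$ the set of those where $U$ may be taken without constant term. Then $A\cN\subseteq\cN^+$, and $\cN^+$ is closed under our restrictions.

We make two observations on unfolding. Let $\omega$ have type $2$. Unless $\omega$ is active at $x$ and $x$ has type $3$, all terms $L$ in the unfolding vanish, so that $K(\omega,x)\in\cN$. Let $\omega$ have type $1$. Unless $\omega$ is active at $x$ and $x$ has type $2$, $3$ or $4$, all terms $L$ vanish again, so that $K(\omega,x)\in\cN+\NA R_1$.

If $x$ has type $3$, comparing the two full rows of $\rho_x$ in (\ref{rowsum}) gives $(R_2-R_0)|_x=\Sigma_2(x)$. This lies in $\cN^+$ by the first observation. Hence $R_1-R_0\in\cN^+$ and $R_1\in\cN$. If $x$ has type $j=1$ or $2$, then
\[
(R_2-R_0)|_x=\sum_{q\in\rho_x,\ q\neq q_x}e_xK([q,j],x+1).
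\]
If $x$ has type $4$, then $(R_2-R_0)|_x=\Sigma_1(x)$ by (\ref{rowsum}), and the next place has type $1$. By the observations, these series lie in $\cN^+$. Therefore $R_2-R_0$ and $R_2-R_1$ lie in $\cN^+$, and (\ref{diag}) gives
\begin{equation}\label{root}
K(\lambda(x),x)\in R_0+\cN^+\qquad\text{for each place }x.
\end{equation}

Now let $x,x+1,y,z$ be the places of a cell. By (\ref{rowsum}) and the two zeros in line $4$ of the table,
\begin{align*}
\overline R_2|_x&=e_xe_{x+1}e_yK(\lambda(z),z),\\
\overline R_2|_{x+1}&=e_{x+1}K(\lambda(y),y)+e_{x+1}e_yK(\lambda(z),z),\\
\overline R_2|_y&=e_yK(\lambda(z),z),
\end{align*}
while $\overline R_2|_z=\overline R_2|_0=0$. Thus $\overline R_2\in\cN^+$. It follows that $\overline R_1,\overline R_0\in\cN^+$, and that $A^*=R_0+\overline R_0=SR_0$ for some $S\in\NA$.

\medskip

\noindent\textit{Second step: an equation for $R_0$.} Put $\cM=\cN+\NA$ and $\cM^+=\cN^++\NA$. Again $A\cM\subseteq\cM^+$, and $\cM^+$ is closed under restrictions. It contains the $\overline R_i$ and $A^*=1+AA^*$. All $K_J(\omega)$ and $K(\lambda(y),y)$ lie in $\cM$. We show by unfolding that $K(\omega,x)\in\cM$, and hence $K^+(\omega,x)\in\cM^+$, for all $\omega$ and $x$. The types are treated in the order $1,2,4,3$.

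For types $1$ and $2$, the diagonal entry of the table does not occur among the terms $L$, since the unfolding stops there. The other entries of these lines are in $\cM^+$, so the assertion holds. By the definition of $R_2$, we deduce $R_2\in\cM^+$. Now all entries of line $4$ are in $\cM^+$, which settles type $4$. By the definition of $R_1$, we deduce $R_1\in\cM^+$. Now all entries of line $3$ are in $\cM^+$, which settles type $3$. Finally $R_0\in\cM^+$, so that the whole table lies in $\cM^+$.

\medskip

\noindent\textit{Third step: the words of $X$.} By the first two equations of (\ref{K}), the second step and (\ref{root}), we have for all places $x,y$
\[
K(\lambda(y),1)\in p_yR_0+\cM^+,\qquad R_0|_x\in s_xK^+(\lambda(x),M)+\cM^+.
\]
If $x\in J$, then $K_J(\lambda(x))$ is $R_0$ or $R_0+\overline R_0$. Hence, by (M2),
\[
R_0|_x\in\Big(\sum_{\beta,y:\ (x,\beta,y)\in\Delta}s_x\beta p_y+\sum_{J\ni x}s_xr_J\Big)R_0+\cM^+.
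\]
Similarly, (M3) and (\ref{rowsum}) at the place $1$ give $\ell_IA^*\in\sum_{y\in I}\ell_Ip_yR_0+\cM^+$. Since $R_0=1+\sum_I\ell_IA^*+\sum_{x=1}^MR_0|_x$, we obtain $R_0\in XR_0+\cM^+$. This is the required equation, and $X+U$ is a factorizing code by Lemma \ref{criterion}. \qed

\section{The scheme of a tile set}

We fix a tile set $(T,H,V,\tau_0)$. We first describe a system attached to a cyclic solution. We then extract from this description a scheme which depends only on the tile set, and which is defined whether or not a solution exists.

\subsection{An automaton}

Let $(N,t_1,t_2,f)$ be a cyclic solution. We use three sets of \textit{colours}, regarded as disjoint:
\[
C_T=T,\qquad C_H=H\cup\{\bot_H\},\qquad C_V=V\cup\{\bot_V\}.
\]
A \textit{block} is a word $z=ba^{k_1}b\cdots a^{k_p}b$, with $p\geq0$. Put $\|z\|=|z|-1$ modulo $N$. A block has one \textit{value} in each set of colours:
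\begin{itemize}
\item in $C_T$, the tile $f(\|z\|)$;
\item in $C_H$, the pair $(f(\|z\|-t_1),f(\|z\|))$ if $p\geq1$ and $k_1+1\equiv t_1$, and $\bot_H$ otherwise;
\item in $C_V$, the pair $(f(\|z\|-k_p-1),f(\|z\|))$ if $p\geq1$ and this pair is in $V$, and $\bot_V$ otherwise.
\end{itemize}

The automaton $Q$ has two kinds of states. The letter $a$ fixes each \textit{fixed} state. A \textit{moving} state has a \textit{phase} $\varphi$ or $\psi$ in $\Z/N\Z$, and $a$ adds $1$ to the phase. We list the components of $Q$; all arrows in the list are transitions labelled $b$.

\medskip

\noindent\textit{Colours.} Each colour $c$ has fixed states $\xi_c^-,\xi_c,\eta_c,\eta_c^+$ and moving states $(c,\varphi,\varepsilon,\tau)$, where $\varepsilon\in\{?,\mathrm{yes},\mathrm{no}\}$ and $\tau\in T$. The transitions are
\begin{gather*}
\xi_c^-\to\xi_c\to(c,0,?,\tau_0),\qquad \eta_c\to\eta_c^+,\\
(c,\varphi,\varepsilon,\tau)\to(c,\varphi+1,\varepsilon',f(\varphi+1)).
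\end{gather*}
Here $\varepsilon'=\varepsilon$ if $\varepsilon\neq\,?$; otherwise $\varepsilon'$ is yes if $\varphi+1=t_1$ and no if not. There is also a transition $\xi_c\to\eta_c$ if $c\in\{\tau_0,\bot_H,\bot_V\}$, and a transition $(c,\varphi,\varepsilon,\tau)\to\eta_c$ if $c$ is one of the following three colours:
\begin{itemize}
\item $f(\varphi+1)\in C_T$;
\item $(f(\varphi+1-t_1),f(\varphi+1))\in C_H$, replaced by $\bot_H$ if $\varepsilon'$ is no;
\item $(\tau,f(\varphi+1))\in C_V$, replaced by $\bot_V$ if this pair is not in $V$.
\end{itemize}
For $c\in C_H\setminus\{\bot_H\}$, we delete the states where $\varepsilon$ is no. Thus $\eta_c\in\xi_cz$ if and only if $c$ is a value of the block $z$.

\medskip

\noindent\textit{Gates.} For $i=1,2$, gate $i$ has fixed states $\sigma_i,\eta_i$ and moving states $\gamma_i(\psi)$. We put $\xi_i=\gamma_i(0)$. The transitions are
\[
\sigma_i\to\xi_i,\qquad\gamma_i(t_i-1)\to\eta_i,\qquad\eta_1\to\eta_1,\qquad\sigma_2\to\sigma_2.
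\]

\medskip

\noindent\textit{The filler.} It has a fixed state $\xi_*$ and moving states $(*,\varphi,\tau)$, with
\[
\xi_*\to(*,0,\tau_0),\qquad(*,\varphi,\tau)\to(*,\varphi+1,f(\varphi+1)).
\]
Let $G(\varphi,\tau)=\{\gamma_2(\psi)\mid(\tau,f(\varphi+t_2-\psi))\in V\}$. Each state with a $b$-transition to $(*,\varphi,\tau)$ has also $b$-transitions to all states of $G(\varphi,\tau)\setminus\{\xi_2\}$. The filler serves only to avoid configurations with two independent phases.

\medskip

\noindent\textit{Counters.} A \textit{counter} $w$ consists of three fixed states, with $w^0\to w^1\to w^2\to w^2$. We call \textit{tests} the five indices $\theta\in\{T,H,V,1,2\}$, and take one counter $w_\theta$ for each test. We add a fixed state $\mu$ with no $b$-transition.

Let $Q_0$ be the set of all fixed states and all moving states of phase $0$ introduced so far. As a set of symbols, it depends only on the tile set. We complete $Q$ by further counters, called \textit{markers}: one marker $m_\theta$ for each test, one marker $m_q$ for each $q\in Q_0$, and a last one $m_\infty$.

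Put $C_1=\{1\}$ and $C_2=\{2\}$. Let $\Gamma_\theta=\{1,2\}$ for $\theta=T,H,V$, and $\Gamma_\theta=\{1\}$ for $\theta=1,2$. Define two subsets of $Q_0$ for each test:
\[
\Xi_\theta=\{\xi_c\mid c\in C_\theta\},\qquad O_\theta=\{\eta_c\mid c\in C_\theta\}\cup\{w_\theta^j\mid j\in\Gamma_\theta\}.
\]

\subsection{Configurations}

A \textit{constraint} consists of an input pair and an output pair of states, according to the following list, where $d\in C_T$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{llll}
&\text{input}&\text{output}&\\
\text{(a)}&\{\xi_c,\xi_d\}&\{\eta_c,\eta_d\}&c=(\tau,\tau')\in C_H\cup C_V,\ d\neq\tau'\\
\text{(b)}&\{\xi_c,\xi_d^-\}&\{\eta_c,\eta_d\}&c=(\tau,\tau')\in C_H,\ d\neq\tau\\
\text{(c)}&\{\xi_c,\xi_d\}&\{\eta_c,\eta_d^+\}&c=(\tau,\tau')\in C_V,\ d\neq\tau\\
\text{(d)}&\{\xi_{\bot_H},\sigma_1\}&\{\eta_{\bot_H},\eta_1\}&\\
\text{(e)}&\{\xi_{\bot_V},\sigma_2\}&\{\eta_{\bot_V},\eta_2\}&
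\end{array}
\]
The \textit{initial configurations} are the following.
\begin{itemize}
\item[(I1)] For each test, $\{m_\theta^0,w_\theta^0\}$ and $\{m_\theta^0,\mu\}\cup\Xi_\theta$. For $\theta=1,2$, we add all the states $\gamma_\theta(\psi)$ to the latter.
\item[(I2)] For each $q\in Q_0$, the set $\{m_q^0,q\}$. We add $\sigma_2$ if $q=\xi_*$, and we add $\sigma_2$ and the states of $G(0,\tau)$ if $q=(*,0,\tau)$.
\item[(I3)] For each constraint, its input pair together with $m_\infty^0$. For (e), we add $\xi_*$.
\end{itemize}
Let $\cD$ be the family of all $\rho u$, with $\rho$ initial and $u\in\{a,b\}^*$. Let $n_0$ be $2^{|Q_0|}$ times the number of initial configurations. It depends only on the tile set.

\begin{lem}\label{config}
\begin{itemize}
\item[(i)] $(Q,\cD)$ is a system, and each configuration contains exactly one marker state.
\item[(ii)] No configuration contains an output pair.
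\item[(iii)] We have $|\rho\cap O_\theta|\leq1$ for $\rho\in\cD$, with equality if $m_\theta^j\in\rho$ for some $j\in\Gamma_\theta$.
\item[(iv)] There is a set $\cD_0\subseteq\cD$ which meets every cycle of $\cD$, and such that each marker state lies in at most $n_0$ members of $\cD_0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In the component of a colour $c$, a configuration has at most one state other than $\eta_c,\eta_c^+$. It has at most one state in the filler and in each counter. In gate $1$, it has either at most one state or exactly the moving states. In gate $2$, only one $b$-transition enters $\eta_2$, and the $b$-successors of $\sigma_2$ differ from those of the filler. The required disjointness follows. The assertion on markers is clear.

Note that $G(\varphi,\tau)a=G(\varphi+1,\tau)$, and that $\xi_2\in G(\varphi,f(\varphi))$ because $f$ is a solution. Since the filler is always accompanied by $\sigma_2$, we obtain by induction:
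\begin{equation}\label{filler}
\text{if }(*,\varphi,\tau)\in\rho\in\cD,\text{ the states $\gamma_2(\psi)$ in $\rho$ are those of }G(\varphi,\tau).
\end{equation}

(ii) The two components of an output pair are occupied together only in configurations coming, by (I3), from a constraint on the same two components. Two such constraints share their input pair or their output pair. So it suffices to check each constraint against its own initial configuration.

No output state is reached by a power of $a$. Let then $u\in a^*za^*$, where $z=ba^{k_1}b\cdots a^{k_p}b$. We have $\eta_c\in\xi_cu$ exactly when $c$ is a value of $z$; this settles (a). If $\eta_d\in\xi_d^-u$, then $p\geq1$ and $d=f(\|z\|-k_1-1)$; this settles (b). If $\eta_d^+\in\xi_du$, then $p\geq1$ and $d=f(\|z\|-k_p-1)$; this settles (c). If $\eta_1\in\sigma_1u$, then $p\geq1$ and $k_1+1\equiv t_1$; this settles (d). If $\eta_2\in\{\sigma_2,\xi_*\}u$, then by (\ref{filler}) the filler was, before the last $b$, in a state $(*,\varphi,\tau)$ with $\gamma_2(t_2-1)\in G(\varphi,\tau)$. This means that $(\tau,f(\varphi+1))\in V$, so $\bot_V$ is not a value of $z$. This settles (e).

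(iii) A configuration meets at most one of the components which contain the states of $O_\theta$, unless $\theta\in\{T,H,V\}$ and it comes from $\{m_\theta^0,\mu\}\cup\Xi_\theta$. In that case both assertions hold because a block has exactly one value in $C_\theta$. Equality is clear for the configurations coming from $\{m_\theta^0,w_\theta^0\}$. For $\theta=1,2$ it remains to note that each word of $a^*ba^*$ maps the set of all $\gamma_\theta(\psi)$ onto $\{\eta_\theta\}$.

(iv) We define the \textit{clock} of a configuration by the first of the following rules which applies. It is the common phase of its moving states with colours in $C_T$; or the common phase of its moving states in the other colours and the filler; or, if the configuration does not come from (I1), the phase of its unique moving gate state; or else $0$. Each letter either adds $1$ to the clock or sets it to $0$. Hence the set $\cD_0$ of configurations with clock $0$ meets every cycle.

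All phases in a configuration equal the clock, with three exceptions. In (I1), all phases of a gate may be present. In the presence of the filler, the moving states of gate $2$ are given by (\ref{filler}). For constraint (b), when both colours have a moving state, the phase for $c$ is the clock plus $t_1$, because the states where $\varepsilon$ is no were deleted. Thus a member of $\cD_0$ is determined by its marker state, an initial configuration from which it comes, and the subset of $Q_0$ obtained by removing the marker and replacing all phases by $0$.
\end{proof}

\subsection{The scheme}

We take one cell for each $q\in Q_0$; its \textit{marker} is $m_q^0$. For each marker state $m$ we take $n_0$ cells, called \textit{marker cells}; their marker is $m$. The cells are put in any fixed order. We identify each $q\in Q_0$ with the place of type $1$ of its cell. We identify each marker state $m$ with the place of type $1$ of the first of its $n_0$ marker cells, and denote by $\widetilde m$ the place of type $2$ of that cell.

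The set $\Delta$ consists of the $a$-loops at all fixed states, the transitions of all counters, the copies of the marker transitions on the places $\widetilde m$, and the $b$-transitions
\[
\xi_c^-\to\xi_c,\quad\eta_c\to\eta_c^+,\quad\xi_{\tau_0}\to\eta_{\tau_0},\quad\sigma_i\to\xi_i,\quad\eta_1\to\eta_1,\quad\sigma_2\to\sigma_2,
\]
for all colours $c$ and $i=1,2$. The rows are as follows, where $\theta$ ranges over the tests.
\begin{itemize}
\item[(R1)] $I_\theta=\{m_\theta^0,\mu\}$, and $\{m_\theta^0,w_\theta^0\}$.
\item[(R2)] $\{\widetilde m_\theta^0,x\}$, for $x$ of type $4$ in a cell with marker $m_\theta^0$.
\item[(R3)] $\{m_q^0,q\}$, for $q\in Q_0$.
\item[(R4)] The input pairs.
\end{itemize}
The columns are as follows.
\begin{itemize}
\item[(C1)] $J_\theta=O_\theta\cup\{m_q^0\mid q\in Q_0\setminus O_\theta\}\cup\{\widetilde m_\theta^j\mid j\in\Gamma_\theta\}$.
\item[(C2)] The set $J_0$ of all places of type $1$ in marker cells.
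\item[(C3)] $\{m,x\}$, where $m$ is a marker state and $x$ has type $2$ or $3$, or has type $4$ and lies in a cell whose marker is not $m$.
\item[(C4)] $\{\mu,w_\theta^0\}$, and $\{m_\theta^0,q\}$ for $q\in Q_0\setminus(\Xi_\theta\cup\{\mu,w_\theta^0\})$.
\item[(C5)] $\{m_q^j,o\}$ for $q\in\Xi_\theta\cup\{\mu\}$, $j\in\{1,2\}$ and $o\in O_\theta$, unless $(q,o)=(\xi_c,\eta_c)$ for some $c\in C_\theta$.
\item[(C6)] The output pairs.
\end{itemize}
None of these data involves $N,t_1,t_2$ or $f$. So the scheme and its language $X$ are computable from the tile set.

\subsection{Results}

\begin{thm}\label{reduction}
\begin{itemize}
\item[(i)] If the tile set has a cyclic solution, then its scheme has a model.
\item[(ii)] If $X$ is contained in a finite maximal code, then the tile set has a tiling.
\end{itemize}
\end{thm}

\subsection{Proof of the theorem}

For part (ii) we need a lemma. We use the notation of Section \ref{cuts}.

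\begin{lem}\label{tests}
Suppose that $X$ is contained in a finite maximal code.
\begin{itemize}
\item[(i)] For each block $z$ and each $\theta\in\{T,H,V\}$, there is $c\in C_\theta$ such that $\xi_c\go{a^\nu za^\nu}\eta_c$.
\item[(ii)] For $\theta=1,2$, there is an integer $\kappa_\theta\geq\nu$ such that $\xi_\theta\go{a^{\kappa_\theta}ba^\nu}\eta_\theta$.
\end{itemize}
\end{lem}

\begin{proof}
In case (ii), put $z=b$. Let $j$ be the minimum of $2$ and the number of letters $b$ in $z$; then $j\in\Gamma_\theta$. Consider $W=W(I_\theta,a^{2\nu}za^{2\nu},J_\theta)$. Choose a cut before the first $b$ and a cut after the last $b$, with places $x$ and $y$. Then $x\go{a^kza^l}y$ for some $k,l$. We can choose the cuts so that $l<\nu$, and so that $k<\nu$ in case (i) and $k\geq\nu$ in case (ii). In view of the $a$-loops in $\Delta$, it suffices to prove that $(x,y)=(\xi_c,\eta_c)$ for some $c\in C_\theta$. We apply Lemma \ref{conflict} repeatedly.

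In the copy of $\pi$ containing the first cut, $m_\theta^0$ and $\mu$ are accessible, and $w_\theta^0$ and $\widetilde m_\theta^0$ are coaccessible. By (C3), $x$ is not of type $2$ or $3$. By (C3) and (R2), it is not of type $4$. By (C2) and the row $\{m_\theta^0,w_\theta^0\}$, it is not in a marker cell. So $x\in Q_0$, and (C4) gives $x\in\Xi_\theta\cup\{\mu\}$.

In the copy containing the second cut, $y$ and $m_\theta^j$ are accessible. Moreover $y$ and $m_x^j$ are both accessible in the last copy of $\pi$ of another word, namely $W(\{m_x^0,x\},a^kza^l,J_\theta)$. The marker states $m_\theta^j$ and $m_x^j$ are distinct. Hence (C2) and (C3) force $y\in Q_0$. If $y\notin O_\theta$, then $m_y^0\in J_\theta$ is coaccessible in $W$ together with $y$, which contradicts (R3). So $y\in O_\theta$. Now (C5), applied to $y$ and $m_x^j$, gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
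(i) We use the system $(Q,\cD)$. To the cell of $q\in Q_0$ we attach $q$ and its configuration (I2). To the $n_0$ marker cells of $m$ we attach pairs $(m,\rho)$ with $m\in\rho\in\cD$, so that each member of $\cD_0$ containing $m$ is used; repetitions are allowed. This is possible by Lemma \ref{config}(iv), and because every marker state occurs in some configuration. For each place $x$, the marker of its cell is then the marker state in $\rho_x$.

A cycle of $Q$ without fixed state stays in one component and increases the phase by $1$ at each step, so it meets $Q_0$. Thus (M1) holds. Condition (M2) is clear. The rows (R1), (R3) and (R4) are subsets of initial configurations. A row (R2) is mapped injectively into the second full row of $\rho_x$.

It remains to give an admissible pair $(E,E')$ for each column. For (C1), take
\[
E=O_\theta\cup\{m_q^0\mid q\in Q_0\setminus O_\theta\},\qquad E'=\{m_\theta^j\mid j\in\Gamma_\theta\}.
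\]
A configuration containing $m_q^0$ is the image of the configuration (I2) of $q$ under a power of $a$, so it meets $O_\theta$ only if $q\in O_\theta$. Hence this pair is admissible, by Lemma \ref{config}(i) and (iii).

For (C2), and for (C3) when $x$ has type $3$, let $E$ be the set of all marker states and $E'=\emptyset$. When $x$ has type $2$, take the same $E$ and $E'=\{q_x\}$. When $x$ has type $4$, take $E=\{m\}$ and $E'=\emptyset$. For (C4), (C5) and (C6), let $E$ be the column itself and $E'=\emptyset$. No configuration contains both elements of $E$: this follows from the list of initial configurations for (C4) and (C5), and from Lemma \ref{config}(ii) for (C6).

\medskip

(ii) For $i,j\in\N$, put
\[
u_{ij}=a^\nu b\,(a^{\kappa_1}b)^i(a^{\kappa_2}b)^j\,a^\nu.
\]
By Lemma \ref{tests}, we may choose a tile $d=g(i,j)$ with $\xi_d\go{u_{ij}}\eta_d$. Thanks to the transition $\xi_{\tau_0}\to\eta_{\tau_0}$ of $\Delta$, we may take $g(0,0)=\tau_0$. We show that $g$ is a tiling. By Lemma \ref{conflict}, (R4) and (C6), no word leads from the input pair of a constraint to both states of its output pair.

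Let $i\geq1$, and choose $c\in C_H$ with $\xi_c\go{u_{ij}}\eta_c$. The word $u_{ij}$ begins with $a^\nu ba^{\kappa_1}ba^\nu$, so that $\sigma_1\go{u_{ij}}\eta_1$. By constraint (d), $c$ is a pair $(\tau,\tau')\in H$. By (a), $g(i,j)=\tau'$. Since $u_{ij}=a^\nu ba^{\kappa_1-\nu}u_{i-1,j}$, we have $\xi_d^-\go{u_{ij}}\eta_d$ for $d=g(i-1,j)$. By (b), $g(i-1,j)=\tau$.

Let $j\geq1$, and choose $c\in C_V$ with $\xi_c\go{u_{ij}}\eta_c$. The word $u_{ij}$ ends with $ba^{\kappa_2}ba^\nu$, so that $\sigma_2\go{u_{ij}}\eta_2$. By (e), $c$ is a pair $(\tau,\tau')\in V$. By (a), $g(i,j)=\tau'$. Since $u_{ij}=u_{i,j-1}a^{\kappa_2-\nu}ba^\nu$, we have $\xi_d\go{u_{ij}}\eta_d^+$ for $d=g(i,j-1)$. By (c), $g(i,j-1)=\tau$.
\end{proof}

\section{Codes over a fixed alphabet}

\subsection{Results}

\begin{thm}\label{main}
Let $D$ be a finite alphabet with at least two letters. No recursive set of finite codes over $D$ contains all those which lie in a factorizing code and none of those which have no finite completion. In particular, the inclusion problem over $D$ is undecidable.

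The same holds if one considers only the codes which, for some prime $n$, contain $d^n$ for every letter $d\in D$.
\end{thm}

\begin{cor}
There is no computable function $B$ such that each code over $D$ with words of length at most $k$, if it has a finite completion, has one with words of length at most $B(k)$.
\end{cor}

\begin{proof}
One can decide whether a finite set is a maximal code \cite{BPR}. A computable bound would therefore decide the inclusion problem by a finite search.
\end{proof}

\subsection{Proof of the theorem}

Let $0,1$ denote two letters of $D$. Take a tile set, the alphabet $A=\{c_1,\ldots,c_k\}$ of its scheme, and a prime $n\geq k+4$. Define a morphism $h:A^*\to D^*$ by
\[
h(c_i)=110^i10^{\,n-3-i}.
\]
These words have length $n$, end with $0$, and contain $11$ only as a prefix. Let $Z$ consist of the words $d^n$, $d\in D$, and of the words $v\,h(s_xr_{J_0})$, where $x$ is a place and $v$ is a nonempty proper suffix of a word of $h(A)$.

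A word of the second kind contains $h(r_{J_0})$ only as a suffix, does not begin with $11$, and has both $0$ and $1$ among its first $n$ letters. Hence $Z$ is a prefix code contained in $(D^n\setminus h(A))D^*$. We put
\[
X'=h(X)\cup Z.
\]

Suppose that the tile set has a cyclic solution. Add empty rows to the scheme until its alphabet $A'$ has $|D|^n$ letters, and extend $h$ to a bijection from $A'$ onto $D^n$. This does not change $X$, and the model of Theorem \ref{reduction} remains a model. Take $R$ and $S$ as in Theorem \ref{completion}. Separating the words which begin with a new letter, we get
\[
R=(X+U_1)R+P_1+(A'\setminus A)A'^*,
\]
where $U_1,P_1$ are nonnegative polynomials and $U_1$ has no constant term. Let $\Pi=\sum_{0\leq i<n}D^i$ and $R'=h(R)\Pi$. Then $D^*=h(S)R'$ and
\[
R'=h(X+U_1)R'+h(P_1)\Pi+(D^n\setminus h(A))D^*.
\]
Since $Z$ is a finite prefix code, the last term equals $(Z+Z')D^*+P'$ for some finite sets $Z',P'$ of nonempty words. We replace $D^*$ there by $h(S)R'$. As $S$ has constant term one, we obtain $R'=YR'+P''$ with nonnegative polynomials $Y,P''$, where $Y$ has no constant term and contains each word of $X'$. By Lemma \ref{criterion}, $X'$ lies in a factorizing code.

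Suppose conversely that $X'$ lies in a finite maximal code $Y$ over $D$. We repeat Section \ref{cuts}, Lemma \ref{tests} and the proof of Theorem \ref{reduction}(ii), replacing each word over $A$ by its image under $h$. The only new point is that a cut of the word $h(W)$ of Lemma \ref{tests} might fall strictly inside the image of a letter $e_i$, $a$ or $b$. Assume that it does. Let $v$ be the rest of this image, and $x$ the place of the position which follows it. In the copy of $\pi$ containing that position, some state $m$ of the marker $m_\theta$ is accessible. Take the prefix of $h(W)$ up to the end of this copy, and append $h(r_{J_0})$. This word has two factorizations in $SY^*$, whose last factors are $v\,h(s_xr_{J_0})$ and $h(s_mr_{J_0})$. The lengths of these factors differ modulo $n$, which is a contradiction. So the proof applies, and the tile set has a tiling.

The set $X'$ is computable from the tile set and contains all $d^n$. Whether it is a code is decided by the test of Sardinas and Patterson \cite{BPR}. If a recursive set as in the theorem existed, the tile sets for which $X'$ is a code belonging to it would contradict Lemma \ref{domino}. \qed

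\section{Appendix: cyclic solutions of tile sets}

We prove Lemma \ref{domino} by the usual encoding of computations into tilings \cite{Wang}. The only additional point is to make the two periods coprime.

Let $E_0,E_1\subseteq\N$ be disjoint recursively enumerable sets which no recursive set separates. Given an integer $n$, construct a deterministic Turing machine as follows. Its tape is infinite to the right, and its first square is marked. It starts on this square, with a blank tape, and enumerates $E_0$ and $E_1$. If $n$ appears in $E_1$, it halts. If $n$ appears in $E_0$, it erases the tape and returns to its initial configuration.

A \textit{symbol} records the content of a square, whether it is marked, and the state if the head is there. Let $\triangleright$ and $\square$ be the initial symbols of the first square and of the other squares. The next symbol of a square is a function $\delta(x,y,z)$ of its symbol $y$ and those of its neighbours. We define $\delta$ on all triples so that it preserves the mark of $y$, ignores $x$ if $y$ is marked, and ignores $z$ if $z$ is marked.

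The tiles are the quadruples $(x,y,z,i)$, with $i\in\{0,1\}$, such that:
\begin{itemize}
\item $y$ contains no halting state;
\item if $z$ is marked, $y$ does not contain a head about to move right;
\item if $i=1$, then $y\in\{\triangleright,\square\}$.
\end{itemize}
The relation $H$ consists of the pairs $((x,y,z,i),(y,z,z',i))$ of tiles. The relation $V$ consists of the pairs $((x,y,z,i),(x',y',z',i'))$ with $y'=\delta(x,y,z)$. Finally $\tau_0=(\square,\triangleright,\square,1)$.

In a tiling, the middle symbols of the bottom line form a sequence over $\{\triangleright,\square\}$ beginning with $\triangleright$. Consider the squares before its second $\triangleright$, or all squares if there is none. By induction, line $j$ shows on these squares the machine at time $j$, whose head neither leaves them nor halts. Hence there is no tiling if $n\in E_1$.

If $n\in E_0$, the machine returns to its initial configuration after some number $q\geq1$ of steps. Choose $p$ prime to $q$ and exceeding by at least $2$ the number of squares visited. Repeat the computation with horizontal period $p$ and vertical period $q$, with $i=1$ exactly at the times divisible by $q$. This defines a map from $\Z/p\Z\times\Z/q\Z\simeq\Z/pq\Z$ to the tiles. It is a cyclic solution, where $t_1,t_2$ are the images of $(1,0)$ and $(0,1)$. A recursive set as in the lemma would thus separate $E_0$ from $E_1$. \qed

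\begin{thebibliography}{99}

\bibitem{BPR} J.~Berstel, D.~Perrin, C.~Reutenauer, \textit{Codes and Automata}, Cambridge University Press, 2010.

\bibitem{Cor} C.~Cordero, Factorizations of cyclic groups and bayonet codes, arXiv:2301.13566.

\bibitem{DF} C.~De Felice, Finite maximal codes and factorizations of cyclic groups, arXiv:2202.09675.

\bibitem{ER} A.~Ehrenfeucht, G.~Rozenberg, Each regular code is included in a maximal regular code, \textit{RAIRO Inform. Th\'eor. Appl.} 20 (1986), 89--96.

\bibitem{GK} Yu.~Gurevich, I.~Koryakov, Remarks on Berger's paper on the domino problem, \textit{Siberian Math. J.} 13 (1972), 319--321.

\bibitem{Lam} Nguyen Huong Lam, Haj\'os factorizations and completion of codes, \textit{Theoret. Comput. Sci.} 182 (1997), 245--256.

\bibitem{LRRP} S.~Lavall\'ee, C.~Reutenauer, V.~Retakh, D.~Perrin, Codes and noncommutative stochastic matrices, arXiv, August 2008.

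\bibitem{Mar} Al.~A.~Markov, An example of an independent system of words which cannot be included in a finite complete system, \textit{Mat. Zametki} 1 (1967), 87--90.

\bibitem{Res} A.~Restivo, On codes having no finite completions, \textit{Discrete Math.} 17 (1977), 309--316.

\bibitem{RSS} A.~Restivo, S.~Salemi, T.~Sportelli, Completing codes, \textit{RAIRO Inform. Th\'eor. Appl.} 23 (1989), 135--147.

\bibitem{Reu} C.~Reutenauer, Noncommutative factorization of variable-length codes, \textit{J. Pure Appl. Algebra} 36 (1985), 167--186.

\bibitem{Wang} H.~Wang, Dominoes and the AEA case of the decision problem, in \textit{Proceedings of the Symposium on the Mathematical Theory of Automata}, 1963, 23--55.

\end{thebibliography}

\end{document}
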